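\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem*{repB}{Theorem \ref{t:det}}
\newtheorem*{repC}{Theorem \ref{t:random}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\F{\mathcal F}
\newcommand\Sym{\mathcal S}
\newcommand\N{\mathcal N}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Op{Op}

\title{H\"older stable recovery of discontinuous wave speeds\\ using echoes from roughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $c$ be a wave speed on $\RR^n$, $n\ge3$, of class $C^s$, $s>2$, between unknown smooth interfaces. Waves are emitted and recorded for a finite time in an arbitrarily small open set. We prove that for almost every such $c$, these data determine both the speed and the interfaces with H\"older stability. The estimate holds locally on an open set of full measure in the region reached by transmitted rays. If there are no interfaces, this set is the whole region on which the data depend. Trapping, caustics and multiple reflections are allowed, no convexity is assumed, and the H\"older exponent is independent of the geometry.
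\end{abstract}

\section{Introduction and background}

The inverse problem for the wave equation is to find a wave speed from waves emitted and recorded in an accessible region. Uniqueness is well understood. For smooth speeds it goes back to Belishev's boundary control method \cite{Bel}. Caday, de Hoop, Katsnelson and Uhlmann \cite{CHKU} proved it, with a reconstruction formula, for speeds that jump across unknown interfaces. They name stability as the other main question of the subject. Without geometric hypotheses, the published stability estimates are of logarithmic type \cite{BKL,FO}, and a closely related problem is exponentially unstable \cite{BLOS}. The H\"older estimates use rays that cross the medium and are recorded again. They require simplicity \cite{SU}, a convex foliation \cite{SUV}, or conditions on the caustics \cite{BZ}, and they concern speeds without jumps. With jumps, there are logarithmic estimates for unique continuation \cite{Fil} and Lipschitz estimates for finite-dimensional families \cite{BHFV}.

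In this paper we show that a typical medium of finite smoothness, with or without jumps, is determined with H\"older stability under none of these conditions. No geodesic through the unknown region needs to return to the receivers.

Let $\omega\subset\RR^n$ be a nonempty bounded open set and $T>0$. For $f\in L^2((0,T)\times\omega)$ let $u^f$ solve
\begin{equation}
Pu^f=(c^{-2}\partial_t^2-\Delta)u^f=f,\qquad u^f=0\ \text{ for }t<0.
\end{equation}
The data is the operator $\F_c\colon f\mapsto u^f|_{(0,T)\times\omega}$, measured in the $L^2\to L^2$ norm. It depends only on the values of $c$ in the set $\Omega$ of points at travel time less than $T/2$ from $\omega$. Our model of a typical medium is an arbitrary background plus the Gaussian field
\begin{equation}
X(x)=\sum_{k\in\mathbb Z^n}\langle k\rangle^{-r-n/2}\,(g_k\cos k\cdot x+g_k'\sin k\cdot x),
\end{equation}
where $g_k,g_k'$ are independent standard normal variables. Almost surely $X\in C^s$ for every $s<r$. Fix a real $\chi\in C_c^\infty((-\pi,\pi)^n)$ equal to a positive constant on an open set $G$. The constant may be arbitrarily small, and by scaling the size of the cube is no restriction.

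The statement of the main theorem uses three notions defined in Section~\ref{s:setup}. A \emph{bounded family} of speeds is the usual a priori class. The distance $\dist_K$ measures the error on $K$ in both the speed and the position of the interfaces. Finally, $\Omega_0\subset\Omega$ is an open set of full measure in the region reached by transmitted rays without self-intersections.

\begin{mainthm}\label{t:main}
Let $n\ge3$ and $2<s<r<\min(2s-2,s+1)$. There is $\mu=\mu(n,s,r)>0$ with the following property. Let $c_0$ be any piecewise $C^s$ wave speed and $c=c_0+\chi X$. Almost surely on the event that $\inf c>0$ and $\Omega\subset G$, for every compact $K\subset\Omega_0$ and every bounded family $\mathcal C$ there is a constant $C$ such that
\begin{equation}\label{e:main}
\dist_K(c,\tilde c)\le C\,\|\F_c-\F_{\tilde c}\|^\mu\qquad\text{for all }\tilde c\in\mathcal C\text{ with }\tilde c=c\text{ on }\omega.
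\end{equation}
If $c_0$ has no interfaces, then $\Omega_0=\Omega$.
\end{mainthm}

The competitor $\tilde c$ is not assumed random, or close to $c$, or to have the same number of interfaces. When $\omega$ is a collar around the unknown domain, $\Omega_0$ contains almost every point of depth less than $T/2$ that is regular in the sense of \cite{CHKU}. These are the points where the reconstruction formula of that paper applies.

The theorem has limits. The constant $C$ depends on $c$ and comes from a compactness argument, and $\mu$ is not optimized. Nothing is claimed in shadow zones behind interfaces. Also, while $s$ may be arbitrarily large, speeds $c$ that are $C^\infty$ between the interfaces belong to the null set which our proof does not cover.

Theorem~\ref{t:main} combines a deterministic and a probabilistic result, which we first state informally. A speed is \emph{rough} if its local Fourier coefficients obey a polynomial lower bound. A ray is \emph{clean} if echoes from its points can be separated from multiple reflections.

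\begin{repB}
If $c$ is rough, then \eqref{e:main} holds near every clean ray.
\end{repB}

\begin{repC}
Almost surely $c_0+\chi X$ is rough, and every point of $\Omega_0$ lies on a clean ray.
\end{repC}

The idea is to send two wave packets from $\omega$ along rays that cross. Roughness at the crossing point produces an echo of polynomial size. It is larger than anything a competitor can produce unless its own rays, with the same initial data, nearly cross as well. These approximate crossings define an approximate isometry between the two media, and conformal rigidity forces it to be close to the identity. We never recover the fine structure of $c$ from the echoes. They serve only to mark points.

That reflectors constrain the background velocity is the principle of seismic velocity analysis. Symes \cite{Sym} showed, for a layered model problem, that roughness makes this stable; see also \cite{SSR}. The geometric problems obtained by postulating a scatterer at every point were studied by Kurylev, Lassas and Uhlmann \cite{KLU} and by de Hoop, Holman, Iversen, Lassas and Ursin \cite{Dix}. Here such geometric data are extracted from the full wave field, with polynomial error bounds and in the presence of interfaces. The frequency truncation of the coefficients in Section~\ref{s:asym} follows Smith \cite{Smi}.

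Section~\ref{s:setup} gives the definitions and reduces the problem to competitors near $c$. Section~\ref{s:asym} shows that the data detect crossings. Section~\ref{s:recovery} recovers the speed and the interfaces, and Section~\ref{s:random} treats random speeds.

\paragraph{Notation and Conventions}
Throughout, $n\ge3$, $s>2$ is not an integer, $s_0=\min(s-2,\frac12)$, and $D=-i\partial$. Unless travel time is mentioned, distances are Euclidean. A family of functions is \emph{negligible} if it is $O(h^N)$ in every Sobolev norm for every $N$, on each side of the interfaces.

\section{Speeds, rays and roughness}\label{s:setup}

\subsection{Domains and wave speeds}

A \emph{(piecewise $C^s$) wave speed} is a function equal to $c_\pm$ on $\{\pm\psi>0\}$, where $\psi,c_+,c_-$ are functions on $\RR^n$ such that, for some constants $M,M_k$,
\begin{gather*}
\|\psi\|_{C^k}\le M_k\ \ (k\ge0),\qquad |\psi|+|\nabla\psi|\ge M^{-1},\qquad \|c_\pm\|_{C^s}\le M,\qquad c_\pm\ge M^{-1},\\
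|c_+-c_-|\ge M^{-1}\quad\text{on }\Gamma=\{\psi=0\}.
\end{gather*}
The interface set $\Gamma$ may be empty, or any finite disjoint union of closed smooth hypersurfaces. A \emph{bounded family} is a set of speeds with common constants $M,M_k$.

The travel time $d(x,y)$ is the infimal length, in the metric $g=c^{-2}dx^2$, of piecewise smooth curves from $x$ to $y$ that meet $\Gamma$ finitely often and transversally. Thus $\Omega=\{d(\cdot,\omega)<T/2\}$. We let $\dist_K(c,\tilde c)$ be the infimum, capped at $1$, of the numbers $a>0$ such that
\begin{itemize}
\item every point of $K\cap\Gamma$ is within $a$ of $\tilde\Gamma$, and every point of $K\cap\tilde\Gamma$ is within $a$ of $\Gamma$;
\item $|c-\tilde c|\le a$ at all points of $K$ farther than $a$ from $\Gamma$.
\end{itemize}

\subsection{Ray trees}

A \emph{leg} is an integral curve of the Hamiltonian $c_\pm(x)|\xi|$ on the level set $c_\pm|\xi|=1$, lying on the corresponding side of $\Gamma$. Its projection is a unit speed geodesic. When convenient we prolong a leg slightly past $\Gamma$, using its own speed $c_\pm$. A leg that hits $\Gamma$ transversally is followed by a reflected leg and, below the critical angle, by a transmitted leg. The tangential component of $\xi$ is preserved.

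Let $\alpha$ be a unit covector over $\omega\setminus\Gamma$. A \emph{branch} of $\alpha$ is a path made of successive legs, starting from $\alpha$ at time $0$ and stopped at any time. Its \emph{itinerary} is its sequence of reflections and transmissions. The branches form the \emph{tree} of $\alpha$, and the purely transmitted path is the \emph{direct ray} $\gamma_\alpha$. We call $\alpha$ \emph{non-glancing} if for $0\le t\le T$ its tree has finitely many hits, all transversal and none at the critical angle. The legs then depend on $\alpha$ in a $C^{1,s_0}$ way.

Consider a $C^1$ family of branches with a common itinerary, for speeds with a common interface, depending on a parameter $a$. Hamilton's equations and homogeneity give
\begin{equation}\label{e:var}
\frac{d}{dt}\,(\xi\cdot\partial_ax)=\frac{\partial_ac}{c}
\end{equation}
on each leg. The quantity $\xi\cdot\partial_ax$ is continuous at hits, since the hit point moves tangentially and $\xi\cdot\dot x=1$ on both legs. In particular, for a fixed speed the form $\xi\cdot dx$ is conserved along branches.

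Let $\Omega_{\rm d}$ be the union of the sets $\gamma_\alpha((0,L))$ over all $\alpha$ and $L<T/2$ such that $\gamma_\alpha$ is defined and injective on $[0,L]$. Define $\Omega_0$ in the same way, using only non-glancing $\alpha$.

\begin{lemma}\label{l:ae}
The set $\Omega_0$ is open, and $\Omega_{\rm d}\setminus\Omega_0$ has measure zero.
\end{lemma}

\begin{definition}
Suppose $\gamma_\alpha(t_0)=\gamma_\beta(t_0)=x$, with $t_0<T/2$. We call $(\alpha,\beta)$ a \emph{pair} with \emph{vertex} $x$. A \emph{meeting} consists of a branch of $\alpha$ and a branch of $\beta$ with the same endpoint and total duration $2t_0$. The pair is \emph{simple} if its only meeting is that of $\gamma_\alpha|_{[0,t_0]}$ and $\gamma_\beta|_{[0,t_0]}$.

Let $\gamma$ be the direct ray of a non-glancing $\alpha_0$, defined slightly beyond a time $L<T/2$. We call $\gamma|_{(0,L]}$ \emph{clean} if $\alpha_0$ has a neighborhood $\mathcal A$ such that, for every $t_0\in(0,L]$, simple pairs are dense in $\Sigma_{t_0}\times\Sigma_{t_0}$, where
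\[
\Sigma_{t_0}=\{\alpha\in\mathcal A:\gamma_\alpha(t_0)=\gamma(t_0)\}.
\]
\end{definition}

The set $\Sigma_{t_0}$ is a manifold of dimension $n-1$, parametrized by the direction of arrival.

\begin{lemma}\label{l:nointerface}
If $\Gamma$ is empty, then $\Omega_0=\Omega$ and every point of $\Omega$ lies on a clean ray.
\end{lemma}

Both lemmas are proved in Section~\ref{s:geom}.

\subsection{Roughness}

Fix $\varphi\in C_c^\infty(\RR^n)$ with $\varphi(0)\ne0$, and let $0<\sigma<\frac12$. The part of $c$ with frequency near $\vartheta\in\RR^n$ is
\[
c_\vartheta=\varphi\big(|\vartheta|^{\sigma-1}(D-\vartheta)\big)c .
\]

\begin{definition}
The speed $c$ is \emph{$(m,\sigma)$-rough} on an open set if, for every compact subset $K$ and all sufficiently large $|\vartheta|$,
\begin{equation}\label{e:rough}
\sup_{|y-x|\le|\vartheta|^{-\sigma}}|c_\vartheta(y)|\ge|\vartheta|^{-m}\qquad\text{for all }x\in K.
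\end{equation}
\end{definition}

\subsection{Reduction to nearby speeds}

We need uniqueness for local data and finite smoothness. The proof is the harmonic function argument of Belishev and Blagovestchenskii, also used in \cite{CHKU}.

\begin{lemma}\label{l:unique}
If $\F_{\bar c}=\F_c$, then $\bar c=c$ almost everywhere on $\Omega$.
\end{lemma}

\begin{proof}
By Tataru's theorem \cite{Tat}, $H^1$ solutions of a wave equation with time-independent $C^1$ coefficients continue uniquely across non-characteristic surfaces. Hence vanishing propagates along any curve avoiding $\Gamma$, the time interval shrinking at each end by the length of the curve. A solution that vanishes on one side of $\Gamma$ near a point solves, in a full neighborhood, the equation with the speed $c_\pm$ of the other side. So vanishing also propagates across $\Gamma$.

Let $f$ range over $C_c^\infty((0,T/2)\times\omega)$. By finite speed of propagation the functions $u^f(T/2)$ lie in $L^2(\Omega,c^{-2}dx)$. They are dense there. Indeed, if $\phi$ is orthogonal to them, the solution with Cauchy data $(0,\phi)$ at time $T/2$ vanishes on $(0,T/2)\times\omega$. By oddness it vanishes on $(0,T)\times\omega$, so $\phi=0$.

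The function $W(t,t')=\int c^{-2}u^f(t)u^{f'}(t')\,dx$ satisfies
\[
(\partial_t^2-\partial_{t'}^2)W=\int_\omega\big(f(t)u^{f'}(t')-u^f(t)f'(t')\big)\,dx,
\]
so $\F_c$ determines $W(T/2,T/2)$. For $H$ harmonic on $\RR^n$, we have $\int c^{-2}u^f(T/2)H\,dx=\iint(T/2-t)fH\,dx\,dt$, independently of $c$. By density, $\F_c$ determines $\int_\Omega c^{-2}|H|^2$, and by polarization $\int_\Omega c^{-2}HH'$. Every $e^{ik\cdot x}$ is a product $HH'$ of harmonic exponentials, so $\mathbf 1_\Omega c^{-2}$ is determined.
\end{proof}

\begin{lemma}\label{l:reduce}
Let $c_j$ lie in a bounded family, and suppose $\|\F_{c_j}-\F_c\|\to0$. Along a subsequence the following holds. For every $T'<T$ one can alter $c_j$, for large $j$, without changing it near $\{d(\cdot,\omega)\le T'/2\}$ and without changing its data up to time $T'$, so that
\begin{equation}\label{e:conv}
\psi_j\to\psi\text{ in }C^\infty,\qquad c_{j,\pm}\to c_\pm\text{ in }C^2,\qquad\sup_j\|c_{j,\pm}\|_{C^s}<\infty.
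\end{equation}
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli, a subsequence of $(\psi_j,c_{j,\pm})$ converges locally and defines a speed $\bar c$. The energy estimate gives $\F_{\bar c}=\F_c$. So $\bar c=c$ on $\Omega$, and their interfaces agree there because the jumps are nonzero.

Take $T'<T''<T$ and $\chi_0\in C_c^\infty(\Omega)$ equal to $1$ near $\{d(\cdot,\omega)\le T''/2\}$. There are diffeomorphisms $\Theta_j\to\mathrm{id}$ in $C^\infty$, equal to the identity outside a compact set, with $\Theta_j^{-1}\Gamma_j=\Gamma$ near $\operatorname{supp}\chi_0$. On each side of $\Gamma$, the function $e_j=\chi_0\,(c_j\circ\Theta_j-c)$ is bounded in $C^s$ and tends to zero uniformly. Replace $c_j$ by $(c+e_j)\circ\Theta_j^{-1}$. Extending $e_j$ from each side gives \eqref{e:conv}. The travel times converge, so for large $j$ the altered region is more than $T'/2$ away from $\omega$.
\end{proof}

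In Sections~\ref{s:asym} and~\ref{s:recovery}, $c$ is $(m,\sigma)$-rough on $\Omega$ with
\begin{equation}\label{e:m}
0<m<\min(2s-2,s+1).
\end{equation}
We write $\tilde c$ for the general term of a sequence satisfying \eqref{e:conv}, with $\tilde c=c$ on $\omega$, whose data up to time $T'$ differ from those of $c$ by at most $\epsilon>0$, where $\epsilon\to0$. All statements are made for sufficiently late terms, with constants uniform along the sequence.

\section{Asymptotic analysis}\label{s:asym}

We use the scales
\[
h=\epsilon^{1/(m+1)},\qquad\delta=h^\kappa,\qquad\ell=h/\delta,\qquad\varrho=\delta^{1/3}.
\]
By \eqref{e:m} we can fix $0<\kappa<\min(\sigma,\frac13)$ so small that
\begin{equation}\label{e:kappa}
\ell^sh\delta^{-5}+\ell^{2s-1}h^{-1}=o(h^m).
\end{equation}
Let $c_{\pm,h}=b(\ell D)c_\pm$, where $b\in C_c^\infty$ is real, even and equal to $1$ near $0$. Then $\|c_\pm-c_{\pm,h}\|_{C^k}\le C\ell^{s-k}$ for $k\le2$, and $\|c_{\pm,h}\|_{C^k}\le C_k\ell^{2-k}$ for $k\ge2$. Let $c_h$ equal $c_{\pm,h}$ on $\{\pm\psi>0\}$, and write
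\[
P=P_h+q\,\partial_t^2,\qquad P_h=c_h^{-2}\partial_t^2-\Delta,\qquad|q|\le C\ell^s.
\]
The constructions of the next two subsections apply uniformly to $c$ and $\tilde c$.

\subsection{Wave packets and beams}

A \emph{packet} centered at $(y_0,\eta_0)\in T^*\RR^n$ is a family of functions $v$ such that
\[
\|Y^Iv\|_{L^2}\le C_I\quad\text{for all multi-indices }I,\qquad Y=\Big(\frac{y-y_0}\delta,\ \frac{hD-\eta_0}\delta\Big).
\]
The order of the factors is immaterial, because $h\le\delta^2$. A packet is negligible outside $|y-y_0|\le\sqrt\delta$. Moving the center by $O(\delta)$ does not change the notion.

Regard a prolonged leg as a curve $(z,\zeta)=((t,x),(-1,\xi))$, and let $P_h$ be formed with the smoothed speed of that leg on both sides of $\Gamma$. We use two coordinate systems $z=(z^0,z')$. In the first, $z^0=t$ and $z'=x$. In the second, valid near a hit, $z^0$ is the signed distance $x_\perp$ to $\Gamma$, and $z'$ consists of $t$ and coordinates of the nearest point of $\Gamma$. In both cases the leg can be parametrized by $\tau=z^0$, and $\zeta_0\ne0$ on it.

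A \emph{beam} is a family $u$ such that $P_hu$ is negligible and, for every $k$, the function
\begin{equation}\label{e:beam}
\big((hD_0-\zeta_0(\tau))/\delta\big)^ku\,\big|_{z^0=\tau}
\end{equation}
is a packet centered at $(z'(\tau),\zeta'(\tau))$, uniformly in $\tau$.

\begin{lemma}\label{l:beam}
\textup{(a)} Every packet on a slice $\{z^0=\tau\}$, centered on the leg, is the restriction of a beam. The beam is unique up to a negligible term.

\textup{(b)} The two coordinate systems give the same notion of beam.

\textup{(c)} Let $z^0=t$, and let $y(t)$ be the position on a trajectory that is $O(\delta)$-close to the leg in phase space. If $\ell^{-|I|}(y-y(0))^Iu(0)$ is a packet for every $I$, then so is $(\ell+\delta|t|)^{-|I|}(y-y(t))^Iu(t)$, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $\Sym$ be the class of symbols $a(z,\zeta')$ with $|\partial_z^I\partial_{\zeta'}^{I'}a|\le C_{II'}\ell^{-|I|}$, quantized as $\Op(a)=a(z,hD')$. After rescaling $z$ by $\ell$, this is the standard class $S(1)$ with semiclassical parameter $\delta$ \cite[Ch.~4]{Zw}. So these operators are bounded on $L^2$, and $a\#a'-aa'\in\delta\Sym$. If $\partial_za'\in\Sym$, this remainder is in $h\Sym$.

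Let $Q$ stand for any operator with symbol in $\Sym$. Each $[Y_j,Q]$ is again of this form, so $Q$ preserves packets. If $a,\partial_za\in\Sym$, Taylor's formula gives
\begin{equation}\label{e:taylor}
\Op(a)=a(\text{center})+\delta\Big(Q+\sum_jQY_j\Big).
\end{equation}
These facts remain true near a slice if we freeze the center at $\tau$ and add $(z^0-\tau)/\delta$ and $(hD_0-\zeta_0(\tau))/\delta$ to the list $Y$.

\emph{Factorization.} Up to a nonvanishing factor and conjugation by a smooth function, $h^2P_h$ equals $(hD_0)^2-\mathcal L(z,hD')$. The principal symbol of $\mathcal L$ is positive near the leg. Let $a_0$ be its square root with the sign of $-\zeta_0$, cut off outside a fixed neighborhood of the leg. Then $a_0$ is real and $a_0,\partial_za_0,\partial_z^2a_0\in\Sym$. We seek $A=\Op(a)$ with $A^2-[hD_0,A]=\mathcal L$ near the leg. For $a=a_0$ the error is in $h\Sym$. If the error is $e\in h\delta^k\Sym$, subtracting $e/2a_0$ from $a$ near the leg leaves an error in $h\delta^{k+1}\Sym$. Asymptotic summation gives $a\in a_0+h\Sym$ such that
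\[
(hD_0)^2-\mathcal L=(hD_0-A)(hD_0+A),
\]
up to an operator that is negligible on packets centered on the leg.

\emph{Propagation.} We have $A-A^*=hQ$. Let $Y$ have the moving center $(z'(z^0),\zeta'(z^0))$. The symbol of $[hD_0+A,Y_j]$ is $h/\delta$ times the difference between a component of the Hamilton field of $a_0$ and the corresponding velocity of the center, up to a constant factor and a term in $h\Sym$. This difference is $O(\ell)$ at the center. By \eqref{e:taylor}, $[hD_0+A,Y_j]=h(Q+\sum_kQY_k)$. Write $\|v\|_N=\sum_{|I|\le N}\|Y^Iv\|$. Gronwall's inequality gives
\begin{equation}\label{e:gronwall}
\|u(\tau)\|_N\le C_N\|u(\tau')\|_N+\frac{C_N}h\Big|\int_{\tau'}^\tau\|(hD_0+A)u\|_N\,dz^0\Big|.
\end{equation}

(a) Solve $(hD_0+A)u=0$ with the given data. Then \eqref{e:gronwall} gives \eqref{e:beam} for $k=0$. The cases $k>0$ follow by induction from $(hD_0-\zeta_0(\tau))u=-(A+\zeta_0(\tau))u$ and \eqref{e:taylor}.

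Conversely, let $u$ be a beam and $v=(hD_0+A)u$. Then $v$ satisfies the bounds \eqref{e:beam}, and $(hD_0-A)v$ is negligible. With the frozen list $Y$, we have $hD_0-A=2\zeta_0(\tau)+\delta(Q+\sum QY_j)$. So each bound for $v$ is at most $C\delta$ times a bound of the next order, plus a negligible term. By iteration $v$ is negligible, and uniqueness follows from \eqref{e:gronwall}.

(b) For a point $z$, let $z(\tau)$ be a nearest point of the leg. The bounds \eqref{e:beam} imply
\[
\big\|\big((hD_z-\zeta(\tau))/\delta\big)^Iu\big\|_{L^2(B(z,\delta))}\le C_{IN}\,\delta^{1/2}\big\langle|z-z(\tau)|/\delta\big\rangle^{-N}.
\]
This family of estimates is invariant under smooth changes of coordinates. In the other system it gives \eqref{e:beam} in mean square over $\tau$-intervals of length $\delta$. The argument just given works in these norms and shows that $(hD_0+A)u$ is negligible. Averaging \eqref{e:gronwall} over $\tau'$ then gives uniform bounds.

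(c) Put $w=y-y(t)$ and $R=\ell+\delta|t|$, and use induction on $|I|$. Up to a negligible term,
\[
(hD_t+A)w^Iu=\frac hi\sum_jI_j\Op(\partial_{\xi_j}a-\dot y_j)\,w^{I-e_j}u+\sum_{I'\le I,\ |I'|\ge2}h^{|I'|}Q\,w^{I-I'}u.
\]
By \eqref{e:taylor} and $h\le\delta R$, the right side is $h\delta R^{|I|-1}$ times a packet. Now apply \eqref{e:gronwall}.
\end{proof}

\subsection{Reflection and transmission}

\begin{lemma}\label{l:tree}
Let $\alpha$ be non-glancing and $2t_0<T$. A beam along a piece of $\gamma_\alpha$ extends to a function $U\in H^2((0,2t_0)\times\RR^n)$ such that $P_hU$ is negligible and $\|(hD_t)^kU\|_{L^2}\le C_k$. Up to a negligible term, $U$ is a sum of one beam for each leg, restricted to its side of $\Gamma$, and one boundary layer at each total reflection. In particular, $U$ is negligible at distance more than $C\sqrt\delta$ from the tree in space-time. The bounds are locally uniform in $\alpha$.
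\end{lemma}

\begin{proof}
Consider one hit. By Lemma~\ref{l:beam}, the incident, reflected and transmitted beams correspond to their traces $v_{\rm i},v_{\rm r},v_{\rm t}$ on $\RR\times\Gamma$. These are arbitrary packets with a common center. By \eqref{e:beam}, the traces of their derivatives $hD_{x_\perp}$ are $\mathsf N_\bullet v_\bullet$, where $\mathsf N_\bullet=\nu_\bullet+\delta R_\bullet$, $R_\bullet$ preserves packets, and $\nu_\bullet$ is the normal component of the covector. Here $\nu_{\rm r}=-\nu_{\rm i}$, and $\nu_{\rm t}$ has the sign of $\nu_{\rm i}$.

Beyond the critical angle $\nu_{\rm t}$ is imaginary and nonzero, and a boundary layer in $x_\perp>0$ replaces the transmitted beam. Put $\varsigma=x_\perp/h$. Taylor expansion gives $\mathcal L\sim\nu_{\rm t}^2+\delta R_0+\sum_{k\ge1}\delta^k\varsigma^kR_k$, with $R_k$ preserving packets. Solving constant coefficient differential equations in $\varsigma$ successively, we obtain an asymptotic solution $\sum_k\delta^kp_k(\varsigma)e^{-|\nu_{\rm t}|\varsigma}$ with trace $v_{\rm t}$. The $p_k$ are polynomials whose coefficients are packets. So $\mathsf N_{\rm t}$ has the same form as before.

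Continuity of $U$ and of its normal derivative means
\[
v_{\rm r}=v_{\rm t}-v_{\rm i},\qquad(\mathsf N_{\rm i}-\mathsf N_{\rm r})v_{\rm i}=(\mathsf N_{\rm t}-\mathsf N_{\rm r})v_{\rm t}.
\]
The leading terms $2\nu_{\rm i}$ and $\nu_{\rm t}+\nu_{\rm i}$ are nonzero. An asymptotic Neumann series therefore solves this system with either $v_{\rm i}$ or $v_{\rm t}$ prescribed. We prescribe $v_{\rm t}$ to go back along the direct ray, and then $v_{\rm i}$ to go forward through the rest of the finite tree. The remaining jumps are negligible, and a negligible correction removes them.
\end{proof}

\subsection{Detection of crossings}

For a pair $(\alpha,\beta)$ with $2t_0<T'$, draw the tree of $\alpha$ in $[0,2t_0]\times\RR^n$, and draw the tree of $\beta$ with time reversed by $t\mapsto2t_0-t$. Meetings are the intersections of these \emph{two trees}. Let $\xi,\eta$ be the covectors of the direct rays at the vertex $x$. We consider a compact set of non-glancing pairs such that $|\xi+\eta|\ge1/C$, and such that the two direct legs through the vertex satisfy
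\begin{equation}\label{e:sep}
|\gamma_\alpha(t)-\gamma_\beta(2t_0-t)|\ge|t-t_0|/C.
\end{equation}

\begin{proposition}\label{p:cross}
Suppose $\dist(x,\Gamma)\ge\varrho$. Suppose also that any two legs, one from each tree, are at least $\varrho$ apart in space-time, unless they are the two direct legs through the vertex. Then the two trees of $(\alpha,\beta)$ for the speed $\tilde c$ come within $\varrho$ of each other.
\end{proposition}

\begin{proof}
\emph{The experiment.} Fix $0\le\phi\in C_c^\infty(\RR^n)$ with $\phi(0)>0$. We will choose a point $x_2$ with $|x_2-x|\le3\delta$. Let $u$ be the beam along $\gamma_\alpha$ whose value at time $t_0$ is
\[
\ell^{-n/2}\int\phi(a)\,e^{i(y-x_2)\cdot(\xi+\delta a)/h}\,da.
\]
Define $v$ along $\gamma_\beta$ in the same way, with $\eta$ in place of $\xi$. Extend them to $U_\alpha,U_\beta$ by Lemma~\ref{l:tree}. Let $\theta(t)$ be a fixed smooth function rising from $0$ to $1$ at small positive times, while the direct rays are still in $\omega\setminus\Gamma$. Put
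\[
U=\theta U_\alpha,\qquad V(t)=(\theta U_\beta)(2t_0-t).
\]
Up to negligible terms, $P_hU=f$ and $P_hV=f^*$, where $f,f^*$ are supported in $(0,2t_0)\times\omega$ and have $L^2$ norm $O(h^{-1})$. The \emph{echoes} $E=\iint(\F_cf)f^*$ and $\tilde E=\iint(\F_{\tilde c}f)f^*$ therefore satisfy
\begin{equation}\label{e:data}
|E-\tilde E|\le C\epsilon h^{-2}=o(h^{m-2}\ell).
\end{equation}

Write $u^f=U+w$. Then $Pw=-qU_{tt}$ up to a negligible term, so the energy estimate gives $\|w_t\|_{L^2}\le C\ell^sh^{-2}$. Pair the equation $P_hw=-qU_{tt}-qw_{tt}$ with $V$. Since $|\iint qw_tV_t|\le C\ell^{2s}h^{-3}$, we obtain from \eqref{e:kappa}
\begin{equation}\label{e:born}
E=\iint Uf^*-\iint q\,U_{tt}V+o(h^{m-2}\ell).
\end{equation}

\emph{The competitor's echo.} Near the start of the rays $c_h-\tilde c_h$ is negligible, so the initial beams are also beams for $\tilde c$. Extend them along the $\tilde c$-trees. This gives \eqref{e:born} for $\tilde E$, with the same $f,f^*$. If the two $\tilde c$-trees stay $\varrho\gg\sqrt\delta$ apart, both integrals are negligible, and $\tilde E=o(h^{m-2}\ell)$. By \eqref{e:data}, it remains to choose $x_2$ so that $|E|\ge h^{m-2}\ell/C$.

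\emph{The true echo.} From now on $c$ means the function $c_\pm$ of the side containing $x$, and time is measured from $t_0$. By hypothesis, the only contribution to the integrals in \eqref{e:born} that is not negligible comes from $u_{tt}(t)v(-t)$ with $|t|\le C\sqrt\delta$. For $|t|\ge\ell/\delta$, Lemma~\ref{l:beam}(c) concentrates these two factors at scale $\delta|t|$ around points that are $|t|/C$ apart. So we may restrict to $|t|+|y-x_2|\le C\ell/\delta$.

Let $x_1$ be a point with $|x_1-x_2|\le\ell/\delta$, and put $c_1=c(x_1)$. Let $u^0(t)=e^{-ic_1t|D|}u(0)$, and define $v^0$ likewise. For $|t|\le C\ell/\delta$ we have $\|(hD_t+A)u^0\|\le C\ell/\delta$. Hence
\[
\|u(t)-u^0(t)\|\le C(\ell/\delta)^2/h=Ch\delta^{-4}.
\]
The same bound holds after applying $(hD_t)^2$, which acts on both functions as $A^2$ up to $O(\ell/\delta)$. It also holds for $v-v^0$. In the region of integration, $q=-2c_1^{-3}(c-c_h)+O(\ell^{s+1}/\delta)$. The total error from these replacements is $O(h^{-2}\ell^s\cdot\ell h\delta^{-5})$, so by \eqref{e:kappa}
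\[
E=-\frac2{c_1^3h^2}\iint(c-c_h)\,\big((hD_t)^2u^0\big)(t)\,v^0(-t)\,dy\,dt+o(h^{m-2}\ell).
\]
Put $\vartheta=-(\xi+\eta)/h$. At the point $x_2+y$, the product of the two waves is
\[
\ell^{-n}e^{-i\vartheta\cdot y}\iint\phi(a)\phi(a')\,c_1^2|\xi+\delta a|^2\,e^{i(y\cdot(a+a')-t\varpi)/\ell}\,da\,da',\qquad\varpi=c_1\frac{|\xi+\delta a|-|\eta+\delta a'|}\delta.
\]
Since $|\xi|=|\eta|$ and $\xi+\eta\ne0$, the map $(a,a')\mapsto(a+a',\varpi)$ is a submersion vanishing at $0$, uniformly as $\delta\to0$. So the double integral is a Schwartz function of $(t,y)/\ell$, and we may integrate over all $(t,y)$. The integral of the product in $t$ is $\ell^{1-n}e^{-i\vartheta\cdot y}\int J(k)e^{-iy\cdot k/\ell}\,dk$. Here $J$ is bounded in $C_c^\infty$, is at least $1/C$ on a fixed ball about $0$, and depends on $x_1$ but not on $x_2$. The spectrum of $c_h$ is far from $\vartheta$, so
\begin{equation}\label{e:echo}
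E=-2(2\pi)^nc_1^{-3}h^{-2}\ell\,\big[J(\ell(D-\vartheta))c\big](x_2)+o(h^{m-2}\ell).
\end{equation}

\emph{Choice of the points.} Let $\varphi_0$ be a cutoff supported in that fixed ball and equal to $1$ near $0$, and put $c^\flat=\varphi_0(\ell(D-\vartheta))c$. Since $\kappa<\sigma$, the function $c_\vartheta$ is the convolution of $c^\flat$ with a kernel that is bounded in $L^1$ and negligible outside radius $\delta$. Because $\dist(x,\Gamma)\ge\varrho$, passing from the speed to $c_\pm$ changes $c_\vartheta$ negligibly near $x$. So \eqref{e:rough} provides $x_1$ with $|x_1-x|\le2\delta$ and $|c^\flat(x_1)|\ge h^m/C$. This fixes $J$.

In turn, $c^\flat$ is the convolution of $J(\ell(D-\vartheta))c$ with the kernel of $(\varphi_0/J)(\ell(D-\vartheta))$. This kernel is bounded in $L^1$ and negligible outside radius $\ell/\delta\le\delta$. So there is $x_2$ within $\ell/\delta$ of $x_1$ at which the bracket in \eqref{e:echo} has modulus at least $h^m/C$.
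\end{proof}

\section{Wave speed and interface recovery}\label{s:recovery}

We now turn approximate crossings into the stability estimate.

\begin{mainthm}\label{t:det}
Let $c$ be $(m,\sigma)$-rough on $\Omega$, where $0<m<\min(2s-2,s+1)$. Let $K$ be a compact set each of whose points lies on a clean ray. Then \eqref{e:main} holds for every bounded family $\mathcal C$, with $\mu>0$ depending only on $n,s,m,\sigma$. If $c$ has no interfaces, $K$ may be any compact subset of $\Omega$.
\end{mainthm}

Fix a clean ray $\gamma|_{(0,L]}$ and take $T'>2L$. Shrink $\mathcal A$ so that its covectors are non-glancing and lie over a small ball in $\omega\setminus\Gamma$, and so that rays in the same $\Sigma_{t_0}$ arrive with nearby directions. We write $O(\varrho^+)$ for $O(\varrho^b)$ with some $b=b(n,s)>0$.

\subsection{Approximate isometries}

Choose a simple pair in $\Sigma_{t_0}\times\Sigma_{t_0}$, with vertex $x_0=\gamma(t_0)$. Let $B$ be a small ball about $x_0$, or, if $x_0\in\Gamma$, one of the two halves of such a ball. Let $\N,\N'$ be small neighborhoods of the directions of the two rays at $x_0$, on the side of $B$. We call $(B,\N,\N')$ a \emph{chart}.

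For $x\in\overline B$ and a unit covector $\xi$ with direction in $\N\cup\N'$, follow the direct ray backward from $(x,\xi)$ for time $t_0$. Launch the direct ray of $\tilde c$ from the resulting covector. The \emph{companion} $\tilde y(\tau;x,\xi)$ is the position at time $t_0+\tau$ on the corresponding leg of that ray, prolonged if necessary. By \eqref{e:conv}, $\tilde y$ is bounded in $C^{1,s_0}$ and converges in $C^1$ to the geodesic of $c$ through $(x,\xi)$. The property we need is
\begin{equation}\label{e:cross}
\begin{gathered}
\text{for all }(x,\xi,\eta)\in\overline B\times\N\times\N'\text{ there is a small }\tau\text{ with}\\
|\tilde y(\tau;x,\xi)-\tilde y(-\tau;x,\eta)|\le C\varrho.
\end{gathered}
\end{equation}
If $x_0\notin\Gamma$, this follows from Proposition~\ref{p:cross}. Indeed, by simplicity and compactness, the two trees of any nearby pair stay a fixed distance apart, except for the direct legs near the vertex. The same then holds for the $\tilde c$-trees.

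\begin{lemma}\label{l:iso}
Assume \eqref{e:cross}. There is a map $\Phi\colon\overline B\to\RR^n$, bounded in $C^{1,s_0}$ and tending to the identity in $C^1$, such that both points in \eqref{e:cross} equal $\Phi(x)+O(\varrho^+)$, and
\begin{equation}\label{e:iso}
d\Phi^{\mathsf T}d\Phi=\frac{\tilde c_\pm(\Phi(x))^2}{c_\pm(x)^2}\,\mathrm{Id}+O(\varrho^+),
\end{equation}
where $\pm$ is the side of $B$.
\end{lemma}

\begin{proof}
Let $F=\tilde y(\tau;x,\xi)-\tilde y(-\tau;x,\eta)$. Its $\tau$-derivative is the sum $\tilde v+\tilde v'$ of the two velocities, which is close to a fixed vector $e\ne0$. Define $\tau(x,\xi,\eta)$ by $e\cdot F=0$. This function is bounded in $C^{1,s_0}$ and tends to $0$ in $C^1$. It differs by $O(\varrho)$ from the value in \eqref{e:cross}. After substituting it, $F=O(\varrho)$, and by interpolation $dF=O(\varrho^+)$.

Let $\tilde\eta$ be the covector of the second companion. The form $\xi\cdot dx$ vanishes on the variations of $\eta$ with $x$ fixed. By \eqref{e:var} it is conserved, first back to $\omega$ and then along the companion. Thus $\tilde\eta\cdot\partial_\eta\tilde y=0$ at fixed time, and
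\[
O(\varrho^+)=\tilde\eta\cdot\partial_\eta F=\tilde\eta\cdot(\tilde v+\tilde v')\,\partial_\eta\tau.
\]
The coefficient tends to $1+\cos\angle(\xi,\eta)>0$. So $\partial_\eta\tau=O(\varrho^+)$, and likewise $\partial_\xi\tau=O(\varrho^+)$. Fix directions $\xi_0,\eta_0$, and put $\tau_0(x)=\tau(x,\xi_0,\eta_0)$ and $\Phi(x)=\tilde y(-\tau_0(x);x,\eta_0)$. Then
\begin{equation}\label{e:phi}
\tilde y(\tau_0(x);x,\xi)=\Phi(x)+O(\varrho^+)\qquad\text{for all }\xi\in\N.
\end{equation}
This proves the first assertion. By interpolation, \eqref{e:phi} also holds in $C^1$ with respect to $(x,\xi)$.

Move $(x,\xi)$ along its geodesic, with velocity $v$. The initial covector then moves along a geodesic in $\omega$, where $c=\tilde c$, so the companion is merely shifted in time. Differentiating \eqref{e:phi} gives $d\Phi\,v=(1+d\tau_0(v))\,\tilde v+O(\varrho^+)$. With $\tilde g=\tilde c_\pm^{-2}dx^2$, it follows that
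\[
(\Phi^*\tilde g-g-d\tau_0^2)(v,v)-2\,d\tau_0(v)=O(\varrho^+)
\]
for $v$ in an open subset of the $g$-unit sphere. A quadratic form plus a linear form vanishes on such a set only if both forms vanish, by analyticity and parity. By finite dimensionality, $d\tau_0=O(\varrho^+)$ and $\Phi^*\tilde g=g+O(\varrho^+)$.
\end{proof}

\subsection{Crossing an interface}

Near $\Gamma$ the competitor might produce the echo on a reflected leg, since the position of its interface is not yet known to polynomial accuracy. The next lemma excludes this.

\begin{lemma}\label{l:interface}
Let $x_0\in\Gamma$. The simple pair can be chosen so that \eqref{e:cross} holds on both halves of a small ball. On $\Gamma$, the two resulting maps $\Phi$ agree up to $O(\varrho^+)$ and take values within $O(\varrho^+)$ of $\tilde\Gamma$.
\end{lemma}

\begin{proof}
By density and $n\ge3$, we may choose the pair so that its tangential covectors $p,p'$ at $x_0$ are linearly independent and $|p|\ne|p'|$. Let $c_1\ne c_2$ be the speeds at $x_0$ on the near side $x_\perp<0$ and the far side $x_\perp>0$. On side $k$, a ray moves tangentially by $\Lambda_k(p)=p/(c_k^{-2}-|p|^2)^{1/2}$ per unit of normal distance. The vectors
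\[
e_1=\Lambda_1(p)-\Lambda_1(p'),\qquad e_2=\Lambda_2(p')-\Lambda_2(p),\qquad e_3=\Lambda_1(p)+\Lambda_1(p')
\]
are pairwise linearly independent. For $e_1,e_2$ this holds because $(c_1^{-2}-|p|^2)/(c_2^{-2}-|p|^2)$ is strictly monotone in $|p|$.

Parametrize nearby pairs by their vertex $x$ and their tangential covectors at $x$. This parametrization is continuous, and $C^1$ on each closed side of $\Gamma$. Let the \emph{offset} $o$ be the hit point of $\gamma_\alpha$ near $x_0$ minus that of $\gamma_\beta$. Define $\tilde o$ in the same way for $\tilde c$. Then $o=0$ when $x\in\Gamma$, and $\tilde o\to o$ in $C^1$ on each side. Given $\iota>0$, we can shrink the neighborhood so that, with the other parameters fixed,
\begin{equation}\label{e:offset}
\tilde o(x_\perp)=\tilde o(0)+|x_\perp|\,(e_k+O(\iota))\quad\text{on side }k.
\end{equation}
The same formula holds for $o$.

By simplicity, for either speed the two trees can come within $\varrho$ only near $(t_0,x_0)$, on legs adjacent to these two hits. Suppose this happens at distance $\lambda$ from the interface. Following both legs to the interface shows that the offset is $\lambda(e+O(\iota))+O(\varrho)$, where
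\[
e=\begin{cases}
e_1&\text{for two incident legs},\\
-e_1&\text{for two reflected legs},\\
\pm e_3&\text{for one incident and one reflected leg},\\
e_2&\text{for two transmitted legs}.
\end{cases}
\]
For legs on opposite sides, $\lambda$ and the offset are $O(\varrho)$. Let $\mathcal Y$ be the union of the five distinct half-lines $\RR_+e$.

For $|x_\perp|\ge C\varrho$, the offset $o$ is compatible only with the direct legs through the vertex. So Proposition~\ref{p:cross} applies, and the $\tilde c$-trees come within $\varrho$. Consequently
\[
\dist(\tilde o,\mathcal Y)\le C\iota|\tilde o|+C\varrho,
\]
and by Lipschitz continuity this holds for all small $x_\perp$.

We claim that $\tilde o(0)=O(\varrho)$. For a unit vector $a$, the segments $a+[0,1]e_1$ and $a+[0,1]e_2$ cannot both lie in $\mathcal Y$, because $\mathcal Y$ is locally a line away from the origin. By compactness, some point on them is at a fixed positive distance from $\mathcal Y$. Since $\tilde o(0)\to0$, we may apply this with $a=\tilde o(0)/|\tilde o(0)|$ and $|x_\perp|\le|\tilde o(0)|$ in \eqref{e:offset}. We get $|\tilde o(0)|\le C\iota|\tilde o(0)|+C\varrho$, which proves the claim for small $\iota$.

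For $|x_\perp|\ge C'\varrho$, with $C'$ large, \eqref{e:offset} now forces $e=e_k$ on side $k$. So the competitor's near meeting is between the incident legs on the near side, and between the transmitted legs on the far side. This is \eqref{e:cross}, and it extends to $|x_\perp|\le C'\varrho$ by Lipschitz continuity. At $|x_\perp|=C'\varrho$ we have $\lambda=O(\varrho)$. Hence, for $x\in\Gamma$, both maps $\Phi$ are within $O(\varrho^+)$ of the point where the companion of $\gamma_\alpha$ hits $\tilde\Gamma$.
\end{proof}

\subsection{Conformal rigidity along a ray}

Let $\mathcal Kw$ be the trace-free symmetric part of $dw$. For $n\ge3$ and a bounded Lipschitz domain $B$, the conformal Korn inequality \cite{Dain} states that
\[
\|w\|_{H^1(B)}\le C\big(\|\mathcal Kw\|_{L^2(B)}+\|w\|_{L^2(B)}\big).
\]
The kernel of $\mathcal K$ consists of the conformal Killing fields, and no nonzero one vanishes on a piece of hypersurface. By the usual compactness argument, for any piece $Z\subset\overline B$ of a smooth hypersurface,
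\begin{equation}\label{e:korn}
\|w\|_{H^1(B)}\le C\big(\|\mathcal Kw\|_{L^2(B)}+\|w\|_{L^2(Z)}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:det}]
First we check that the maps of neighboring charts agree. Suppose $\gamma(t)\notin\Gamma$ lies in two small charts $(B_i,\N_i,\N_i')$, $i=1,2$, based at times close to $t$. By cleanness there is a simple pair at $\gamma(t)$ with directions in $\N_1\times\N_2'$. It gives a third chart. Choose two different nearby directions in $\N_1\cap\N_3$. The companions in the two charts differ only by a shift of the starting time within $\omega$. So for $x$ near $\gamma(t)$, both $\Phi_1(x)$ and $\Phi_3(x)$ are near $x$ and within $O(\varrho^+)$ of the same two curves, whose directions differ by a fixed angle. Hence $\Phi_1=\Phi_3+O(\varrho^+)$ there. In the same way, $\Phi_3=\Phi_2+O(\varrho^+)$.

In each chart put $w=\Phi-\mathrm{id}$. By \eqref{e:iso}, $|\mathcal Kw|\le C|dw|^2+O(\varrho^+)$. Since $dw\to0$ uniformly, the quadratic term can be absorbed in \eqref{e:korn}, which gives
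\begin{equation}\label{e:step}
\|w\|_{H^1(B)}\le C\|w\|_{L^2(Z)}+O(\varrho^+).
\end{equation}
In a chart based at a small time $t_1$, the rays have not left $\omega$, so $\tau=0$ and $w=0$. Cover $\gamma([t_1,L])$ by a finite chain of charts, ending with those based at $L$. We pass from each chart to the next by the trace theorem and \eqref{e:step}. The hypersurface $Z$ lies in the overlap just discussed, or in $\Gamma$ when we use Lemma~\ref{l:interface}. These estimates are linear, so the exponent does not deteriorate along the chain.

Thus $w=O(\varrho^+)$ in $H^1$ in every chart, and by interpolation also in $C^1$. By \eqref{e:iso}, $\tilde c_\pm=c_\pm+O(\varrho^+)$ on each $\overline B$. The surface $\tilde\Gamma$ is a graph of small slope over $\Gamma$, and by Lemma~\ref{l:interface} its height in each chart is $O(\varrho^+)$. Therefore $\gamma(L)$ has a neighborhood $K'$ with
\begin{equation}\label{e:local}
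\dist_{K'}(c,\tilde c)\le C\epsilon^\mu,\qquad\mu=\frac{b(n,s)\,\kappa}{3(m+1)}.
\end{equation}

Suppose now that \eqref{e:main} fails with this $\mu$. Then there are $c_j\in\mathcal C$, equal to $c$ on $\omega$, and positive $\epsilon_j\ge\|\F_{c_j}-\F_c\|$ with $\dist_K(c,c_j)>j\epsilon_j^\mu$. In particular $\epsilon_j\to0$. Along the subsequence given by Lemma~\ref{l:reduce}, \eqref{e:local} holds near each point of $K$. Since $K$ is compact, this is a contradiction. The last assertion of the theorem follows from Lemma~\ref{l:nointerface}.
\end{proof}

\section{Random wave speeds}\label{s:random}

It remains to verify the hypotheses of Theorem~\ref{t:det} for $c=c_0+\chi X$.

\begin{mainthm}\label{t:random}
Let $r>s$, $0<\sigma<\frac12$ and $m>r+n\sigma/2$. Almost surely on the event $\inf c>0$, the speed $c$ is $(m,\sigma)$-rough on $G$, and every injective direct ray in $G$ of length less than $T/2$ with non-glancing initial covector is clean.
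\end{mainthm}

Theorem~\ref{t:main} follows from Theorems~\ref{t:det} and~\ref{t:random} and Lemma~\ref{l:nointerface}: choose $r<m<\min(2s-2,s+1)$, and then $\sigma$ small. Theorem~\ref{t:random} is the combination of the next three lemmas.

\subsection{Roughness}

\begin{lemma}
Almost surely $c$ is $(m,\sigma)$-rough on $G$.
\end{lemma}

\begin{proof}
On compact subsets of $G$, replacing $\chi$ by its constant value changes $c_\vartheta$ by $O(|\vartheta|^{-\infty})$. So we may assume that $\chi$ is constant. Put $\lambda=|\vartheta|$. The frequencies entering $X_\vartheta$ lie in a half-space, so $X_\vartheta$ is a circular complex Gaussian field. Its variance is $v^2\asymp\lambda^{-2r-n\sigma}$.

Choose $N$ points within $\lambda^{-\sigma}/2$ of $x$, at mutual distances at least $\lambda^{-\sigma}/(2N)$. Summation by parts bounds the correlations between the values of $X_\vartheta$ at these points by $C_N\lambda^{2\sigma-1}$, which tends to $0$. Their joint density is therefore at most $C_Nv^{-2N}$. Whatever $c_0$ is, the probability that $|c_\vartheta|\le2\lambda^{-m}$ at all $N$ points is at most
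\[
C_N\,\lambda^{-2N(m-r-n\sigma/2)}.
\]
For $2^j\le|\vartheta|\le2^{j+1}$, take a net of points $(x,\vartheta)$, $x\in G$, with spacing $2^{-j(m+1)}$. Its size is polynomial in $2^j$. If $N$ is large, the Borel--Cantelli lemma shows that almost surely this event occurs at only finitely many net points. Since $|\partial_\vartheta c_\vartheta|\le C\|c\|_\infty$, \eqref{e:rough} follows.
\end{proof}

\subsection{Separation of multiples}

A \emph{fan} is a nonempty open set of covectors $\alpha$ in a manifold $\{\gamma_\alpha(t_0)=x\}$, whose direct rays are injective on $[0,t_0]$ and stay in $G$. We say that a fan has a \emph{ghost} if there are an itinerary, a time $t^*$ and a point $x^*$ such that every $\alpha$ in the fan has a branch with this itinerary, other than $\gamma_\alpha|_{[0,t_0]}$, that ends at $x^*$ at time $t^*$. All hits are understood to be transversal. A ghost is thus a second perfect focus, such as a mirror image of $x$.

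\begin{lemma}
Almost surely on the event $\inf c>0$, no fan has a ghost.
\end{lemma}

\begin{proof}
Regard a ghost as a point $(X,x,t_0,x^*,t^*)$ of the separable space $C^2(\mathbb T^n)\times\RR^{2n+2}$. Its \emph{type} consists of the itineraries and sides of the two branches, and a rational ball of arrival directions contained in the fan. There are countably many types, so we fix one, and a ghost of this type.

For $\alpha$ in the fan, let $\nu_\alpha$ be arc length on the ghost branch minus arc length on $\gamma_\alpha|_{[0,t_0]}$. This signed measure has nonzero density on a short geodesic arc $E_\alpha\subset G$. If one branch is an initial part of the other, take an arc of their difference next to $x$. Otherwise the ghost branch leaves the direct ray by a reflection, and we take the beginning of the reflected leg. By injectivity, the rest of the direct ray does not meet this arc.

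The form $\xi\cdot dx$ vanishes on the fan and on its images along branches, so these are nowhere tangent to the flow. Hence a given geodesic arc overlaps $E_\alpha$ for at most countably many $\alpha$. Put $N=2n+3$. We can choose $\alpha_1,\dots,\alpha_N$ successively, with directions in the rational ball, so that $E_{\alpha_i}$ meets the supports of the earlier measures in finitely many points. The measures $\chi c^{-1}\nu_{\alpha_i}$ are then linearly independent.

Now vary $(X,x,t_0,x^*,t^*)$, keeping the $N$ arrival directions fixed. Go backward from $x$ along the $i$th direct ray, and then forward along the ghost itinerary, prolonging legs if necessary. Let $y_i$ be the position at time $t^*$, and let $p_i$ be the covector there for the unperturbed parameters. The functions $F_i=p_i\cdot(y_i-x^*)$ are $C^1$ near our ghost and vanish at all nearby ghosts of the same type. By \eqref{e:var}, the derivative of $F_i$ in $X$ at our ghost is the measure $\chi c^{-1}\nu_{\alpha_i}$.

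These measures are supported inside the period cube. So there are $N$ of the variables $g_k,g_k'$ with respect to which $F=(F_i)$ has invertible Jacobian on a neighborhood of our ghost. Fix all the other variables. The zero set of $F$ in this neighborhood is then a $C^1$ manifold of dimension $2n+2<N$, and its projection to the $N$ chosen variables is Lebesgue null. By Fubini's theorem, the ghosts of our type in this neighborhood occur with probability zero. Countably many such neighborhoods cover all ghosts of this type.
\end{proof}

\begin{lemma}
If no fan has a ghost, then every ray as in Theorem~\ref{t:random} is clean.
\end{lemma}

\begin{proof}
Choose $\mathcal A$ so small that its covectors are non-glancing and every $\Sigma_{t_0}$ is a fan. For fixed $(t^*,x^*)$, consider the $\alpha\in\Sigma_{t_0}$ having a branch other than $\gamma_\alpha|_{[0,t_0]}$ that ends at $x^*$ at time $t^*$. For each itinerary this condition is locally closed, and it holds on no open set because there are no ghosts. So these $\alpha$ form a meagre set.

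In particular, for a dense set of $\beta\in\Sigma_{t_0}$, only the direct ray ends at the vertex at time $t_0$. Fix such a $\beta$. In any further meeting of a pair $(\alpha,\beta)$, the branch of $\alpha$ differs from $\gamma_\alpha|_{[0,t_0]}$. By Baire's theorem, it suffices to show that such meetings occur only for a meagre set of $\alpha$.

This has just been shown for meetings at the finitely many hits and ends of the tree of $\beta$. Any other meeting has the form $y_\alpha(t)=y_\beta(2t_0-t)$ and lies off $\Gamma$. If the velocities are opposite there, the covector of a leg of $\alpha$ is prescribed as a function of time. This leaves countably many $\alpha$.

Otherwise, solving one component of the equation gives the meeting time locally as a $C^1$ function $t(\alpha)$. Countably many such functions suffice, and for each of them the full equation defines a locally closed set. Suppose it holds on an open set. Differentiate in $\alpha$ and pair with the covector $p$ of $y_\alpha$. Since $p\cdot\partial_\alpha y_\alpha=0$ by \eqref{e:var},
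\[
p\cdot(\dot y_\alpha+\dot y_\beta)\,dt=0.
\]
The coefficient is $1+\cos\angle(\dot y_\alpha,\dot y_\beta)>0$. So $t(\alpha)$ is locally constant, and we have found a ghost, a contradiction.
\end{proof}

\subsection{Geometric proofs}\label{s:geom}

We finish with the two lemmas of Section~\ref{s:setup}. The first adapts a standard argument for billiards.

\begin{proof}[Proof of Lemma~\ref{l:ae}]
Being non-glancing and having an injective direct ray are open conditions. A direct ray can be traced backward from any point near one of its points. So $\Omega_0$ is open.

Along a fixed itinerary, the time $t$ map is a local diffeomorphism preserving Liouville measure. In particular $\alpha\mapsto\gamma_\alpha(t)$ is a submersion off $\Gamma$. It therefore suffices to show that almost every $\alpha$ is non-glancing.

The tangential and critical covectors over $\Gamma$ have codimension two, so their flowout is null. Hence almost every tree has no such hit. If such a tree is infinite before time $T$, K\"onig's lemma gives a path with infinitely many hits. At each transmission the leg on the slower side is uniformly transversal, so its length is bounded below. Thus the path is eventually purely reflected.

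The purely reflected flow is injective and preserves measure. A covector at which it breaks down within time $a$ is $O(a)$-close to $\Gamma$ and $O(a)$-close to tangential. These covectors have locally measure $O(a^2)$. Dividing $[0,T]$ into intervals of length $a$, we see that the covectors at which it breaks down within time $T$ have locally measure $O(a)$. Let $a\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:nointerface}]
Given $x\in\Omega$, take a minimizing geodesic $\gamma$ from a point $\gamma(-a)\in\omega$ to $x=\gamma(L)$, with $a>0$, $0<L<T/2$ and $\gamma(0)\in\omega$. It is injective slightly beyond $L$, so $x\in\Omega_0$.

Suppose there are non-simple pairs, with vertices on $\gamma((0,L])$, whose covectors tend to the initial covector of $\gamma$. Since \eqref{e:sep} holds near the vertex, their second meetings have $|t-t_0|$ bounded below. In the limit, $\gamma(t)=\gamma(2t_0-t)$ for some $0\le t<t_0\le L$. The reverse of $\gamma|_{[t_0,2t_0-t]}$ is then a second geodesic of length $t_0-t$ from $\gamma(t)$ to $\gamma(t_0)$. This is impossible, because $\gamma$ minimizes on $[-a,t_0]$. So $\gamma|_{(0,L]}$ is clean.
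\end{proof}

\end{document}
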